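\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bg}{\overline{G}}
\newcommand{\bh}{\overline{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\trho}{\widetilde{\rho}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\defi}{defi}

\begin{document}

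\title{The Singer Conjecture for pinched manifolds and Dehn fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Singer Conjecture for all closed manifolds whose sectional curvature is sufficiently close to $-1$. In even dimensions this is a 1984 theorem of Donnelly and Xavier. In odd dimensions the two degrees next to the middle remained open, and the vanishing fails there in the absence of a compact quotient. By the same method we compute all $L^2$-Betti numbers of all sufficiently deep Dehn fillings of an arbitrary non-uniform real hyperbolic lattice, using neither cubulations nor the Atiyah Conjecture. As an application, the Einstein manifolds obtained by long Dehn fillings of any hyperbolic manifold with torus cusps satisfy the Singer Conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Hyperbolic manifolds of finite volume and dimension $n\geqslant 4$ are rigid, but many closed aspherical manifolds are almost hyperbolic. One source of them is Dehn filling, which replaces each torus cusp by a solid torus. Long fillings carry Einstein metrics \cite{And06,Bam}, and their group-theoretic counterparts \cite{Osin,GM} supply many quotients of a lattice. A second source is pinched negative curvature. Gromov and Thurston \cite{GT} found closed manifolds with curvature arbitrarily close to $-1$ and with no hyperbolic metric, and Ontaneda \cite{Ont} showed that every closed smooth manifold of dimension at least two is cobordant to an arbitrarily well pinched one.

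The \emph{Singer Conjecture} asserts that a closed aspherical $n$-manifold $M$ satisfies $b^{(2)}_j(M)=0$ for all $j\neq n/2$; see \cite[Chapter 11]{Luck}. Dodziuk \cite{Dod79} proved it for hyperbolic manifolds. It is known in dimension three, by \cite{LL} and geometrization, and a proof in dimension four has recently been announced \cite{OAI}.

This paper is about the stability of Dodziuk's theorem. The difficulty lies in odd dimensions $n=2k+1$, where $0$ belongs to the spectrum of the Laplacian on $k$-forms on $\HH^n$. A perturbation argument then shows that $b^{(2)}_k$ of an almost hyperbolic manifold is small compared with the volume, but it does not show that it is zero. Previous work has closed this gap in special cases by showing that $b_k^{(2)}$ lies in a discrete set, which requires algebraic information about the fundamental group. We give an analytic argument that needs no such information.

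\subsection*{Pinched manifolds.} Our first main result is the following.

\begin{theorem}[Theorem \ref{thm:pinched}]\label{intro:pinched}
For every $n\geqslant 3$ there is $\eps(n)>0$ such that every closed Riemannian $n$-manifold $M$ with sectional curvature in $[-(1+\eps(n))^2,-1]$ satisfies
\[b^{(2)}_j(M)=0\quad\text{for all } j\neq n/2.\]
\end{theorem}

Donnelly and Xavier \cite{DX} proved this for $|j-n/2|\geqslant 1$, which settles the even-dimensional case. Their estimates were refined in \cite{JX,BB,DS}, but the refinements do not give vanishing in the degrees $(n\pm1)/2$ under any open pinching condition. There is a reason for this. For every odd $n\geqslant 3$ and every $\eps>0$, Anderson \cite{And85} constructed a complete simply connected $n$-manifold with curvature in $[-(1+\eps)^2,-1]$ that does carry non-zero $L^2$ harmonic forms in those degrees. A proof of Theorem \ref{intro:pinched} must therefore use the group action. Among earlier positive results in these degrees, Avramidi, Okun and Schreve \cite{AOS} treated by algebraic methods the Gromov--Thurston branched covers whose degree avoids a finite set of primes.

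\subsection*{Dehn fillings.} Let $G<\Isom(\HH^n)$ be a non-uniform lattice, and let $H_1,\dots,H_p$ represent its conjugacy classes of cusp subgroups. A family of normal subgroups $N_l\lhd H_l$ determines the \emph{Dehn filling} $\bg=G/K$, where $K$ is the normal closure of $\bigcup_lN_l$. We write $\bh_l=H_l/N_l$. A statement holds for \emph{sufficiently deep} fillings if it holds whenever the $N_l$ avoid some fixed finite subset of $G\smallsetminus\{1\}$.

Petrosyan and Sun \cite{PS} began the study of $b^{(2)}_*(\bg)$. For a class of virtually special groups that includes the arithmetic lattices, they proved $b^{(2)}_*(\bg)=b^{(2)}_*(G)$ for those deep fillings in which each $N_l$ lies, with torsion-free quotient, in a suitable finite-index subgroup of $H_l$. They also obtained an approximate equality when $G$ is virtually locally indicable. The hypotheses come from their use of L\"uck approximation and the Atiyah Conjecture. For lattices we remove all of them.

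\begin{theorem}[Theorem \ref{thm:formula}]\label{intro:filling}
Let $G<\Isom(\HH^n)$, $n\geqslant 3$, be any non-uniform lattice. Every sufficiently deep Dehn filling $\bg$ satisfies
\[b^{(2)}_j(\bg)=b^{(2)}_j(G)+c_{n,j}\sum_{l=1}^p\frac1{|\bh_l|}\qquad\text{for all }j,\]
where $1/\infty=0$ and
\[c_{n,j}=\begin{cases}\binom{n-1}{j-1}&\text{if }2\leqslant j<n/2,\\[2pt]
\binom{n-2}{j-2}&\text{if }j=n/2,\\[2pt]
\frac12\binom{n-1}{j-1}&\text{if }j=(n+1)/2,\\[2pt]
0&\text{otherwise.}\end{cases}\]
In particular, $b^{(2)}_*(\bg)=b^{(2)}_*(G)$ if and only if every $\bh_l$ is infinite.
\end{theorem}

\begin{remark}
In odd dimensions both proofs use compactness, so they give no explicit value for $\eps(n)$ or for the required depth. Theorem \ref{intro:filling} concerns lattices only, whereas \cite{PS} also treats other cubulated groups.
\end{remark}

\subsection*{Applications.} In \cite{PS} the Singer Conjecture was verified for certain fillings of a finite cover of an arithmetic manifold. We obtain it for all long fillings of all cusped manifolds.

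\begin{corollary}\label{intro:einstein}
Let $M$ be a finite-volume hyperbolic manifold of dimension at least three with torus cusps. Every closed manifold obtained from $M$ by Dehn filling along sufficiently long slopes satisfies the Singer Conjecture. This applies to the Einstein manifolds of Anderson and Bamler, once the slopes are long enough.
\end{corollary}

Llosa Isenrich, Martelli and Py \cite{LMP} asked whether the middle $L^2$-Betti number of an even-dimensional lattice survives deep Dehn filling. This was answered in \cite{PS} for virtually locally indicable lattices. The next corollary answers it for all lattices, and extends the deficiency bounds of \cite{PS} in the same way.

\begin{corollary}\label{intro:LMP}
Let $\bg$ be a sufficiently deep filling of a non-uniform lattice $G<\Isom(\HH^n)$, $n\geqslant3$.
\begin{enumerate}
\item[(i)] If $n$ is even, then $b^{(2)}_{n/2}(\bg)\geqslant|\chi(G)|>0$.
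\item[(ii)] We have $\defi(\bg)\leqslant 1-b^{(2)}_2(G)$, with strict inequality if some $\bh_l$ is finite.
\end{enumerate}
\end{corollary}

\subsection*{Our approach.} Let $\alpha\neq0$ be an $L^2$ harmonic $k$-form on an almost hyperbolic manifold of dimension $2k+1$. We reach a contradiction in three steps.
\begin{enumerate}
\item[1)] The integral identity of Donnelly and Xavier no longer forces $\alpha=0$, but it forces the radial component of $\alpha$ to be small. It follows that near a typical point $\alpha$ is close to a \emph{plane wave}, that is, a constant horizontal form on the upper half-space.
\item[2)] For closed $L^2$ forms $\alpha,\beta$, the form $\alpha\wedge\beta$ has no flux at infinity. Uniform Gromov hyperbolicity allows us to pass this identity to the limiting plane waves, although these are not square integrable. Hence the boundary values of any two of them have zero wedge product.
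\item[3)] We apply this to the translates of $\alpha$ under the group. By Borel density, the span of the resulting plane waves is invariant under $\SO^+(n,1)$. So, together with a constant form $a$, it contains $*a$. But $a\wedge *a\neq0$.
\end{enumerate}
For Dehn fillings the invariance in the last step comes from the fixed lattice $G$. For pinched manifolds the group varies, and we produce the invariance by choosing the base point at random with a suitable density. The scheme of zooming in at a typical point and excluding an invariant structure at infinity is modeled on the rigidity arguments of Mostow and Sullivan \cite{Sul}.

\subsection*{Structure of the paper.} Section \ref{sec:prelim} collects background material. Section \ref{sec:blowup} contains the blow-up analysis common to both theorems. We prove Theorem \ref{intro:pinched} in Section \ref{sec:pinched} and Theorem \ref{intro:filling} in Section \ref{sec:filling}. The corollaries are deduced in Section \ref{sec:app}.

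\section{Preliminaries}\label{sec:prelim}

\subsection{Harmonic forms}
Throughout, $n\geqslant3$ and differential forms are real. A form is \emph{harmonic} if it is closed and coclosed. For a closed Riemannian manifold $M$, the number $b^{(2)}_j(M)$ vanishes if and only if the universal cover has no non-zero $L^2$ harmonic $j$-form \cite{Dod77}. By the Hodge star, it suffices to consider $j\leqslant(n-1)/2$. For such $j$ we put
\[\kappa=\frac{n-1}2-j\geqslant0.\]
Either $\kappa\geqslant1/2$, or $n=2k+1$, $j=k$ and $\kappa=0$.

Let $Y$ be a complete oriented Riemannian $n$-manifold. We use two consequences of Stokes' theorem, both obtained with the usual cutoff functions. First, if $n=2k+1$, if $\alpha,\beta$ are smooth closed $L^2$ forms of degree $k$, and if $f$ is bounded and Lipschitz, then
\begin{equation}\label{eq:flux}
\int_Y df\wedge\alpha\wedge\beta=0.
\end{equation}
Second, if $\alpha$ is an $L^2$ harmonic $j$-form, then the symmetric tensor
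\[T(V,V')=\tfrac12|\alpha|^2\langle V,V'\rangle-\langle\iota_V\alpha,\iota_{V'}\alpha\rangle\]
is divergence-free. This gives the identity of Donnelly and Xavier \cite{DX}:
\begin{equation}\label{eq:DX}
\int_Y g\,\langle T,\nabla X\rangle+\int_Y T(X,\nabla g)=0.
\end{equation}
Here $g$ is a bounded Lipschitz function and $X$ is a bounded vector field on the support of $g$, with $\nabla X$ bounded except possibly for a singularity $O(1/d(o,\cdot))$ at one point $o$. If $|X|=1$ and $\Pi_X$ denotes the orthogonal projection onto $X^\perp$, then
\begin{equation}\label{eq:trace}
\langle T,\Pi_X\rangle=\kappa|\alpha|^2+|\iota_X\alpha|^2,
\end{equation}
because $\sum_m|\iota_{e_m}\alpha|^2=j|\alpha|^2$ for an orthonormal basis $(e_m)$.

\subsection{Gromov hyperbolicity}
Write $(y|z)_x=\frac12(d(x,y)+d(x,z)-d(y,z))$. A geodesic space is $\delta$-hyperbolic if $(y|z)_x\geqslant\min\{(y|o)_x,(o|z)_x\}-\delta$ for all $x,y,z,o$. We use the standard consequences freely. For example, $(y|z)_x$ equals the distance from $x$ to a geodesic $[y,z]$ up to $O(\delta)$, and geodesics $[x,y]$ and $[x,z]$ stay $O(\delta)$-close until time $(y|z)_x$.

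\begin{definition}
Let $0\leqslant\eps\leqslant1/(2n)$. A \emph{$(\delta,\eps)$-manifold} is a complete connected oriented Riemannian $n$-manifold that is $\delta$-hyperbolic and has sectional curvature in $[-(1+\eps)^2,-1]$.
\end{definition}

From now on $C$ denotes positive constants that depend only on $n$ and $\delta$. In a $(\delta,\eps)$-manifold $Y$, a ball of radius $R$ has volume at most $Ce^{(n-1/2)R}$.

By \cite[Lemma 4.10]{BHK} there is $\lambda=\lambda(\delta)\in(0,1]$, which we now fix, with the following property. For $x\in Y$, the distance function $d_x$ of the length element $e^{-\lambda d(x,\cdot)}ds$ satisfies
\begin{equation}\label{eq:floyd}
d_x(y,z)\geqslant C^{-1}e^{-\lambda(y|z)_x}\min\{1,d(y,z)\}.
\end{equation}

Given a point $o\in Y$, called the \emph{center}, let $v=\nabla d(o,\cdot)$. This is a unit vector field defined almost everywhere. Put
\[w(x,y)=\exp\Big(-\frac\lambda2\,d(x,y)-n\,(o|y)_x\Big).\]
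As seen from $x$, this weight decays quickly in the direction of $o$ and slowly in all other directions. Moving $x$ a bounded distance changes it by a bounded factor.

\begin{lemma}\label{lem:schur}
Let $Y$ be a $(\delta,\eps)$-manifold, and let $g>0$ be a function such that $\log g$ is $\lambda/4$-Lipschitz. Then every measurable $\Phi\geqslant0$ satisfies
\[\int_Y g(x)\int_Y w(x,y)\Phi(y)\,dy\,dx\leqslant C\int_Y g\,\Phi.\]
\end{lemma}

\begin{proof}
Fix $y$ and a geodesic $[o,y]$. For integers $l,m\geqslant0$, consider the points $x$ such that $(o|y)_x\in[m,m+1)$ and such that a closest point to $x$ on $[o,y]$ is at distance in $[l,l+1)$ from $y$. These points lie in a ball of radius $m+C$ and satisfy $d(x,y)\geqslant l-C$. Since $g(x)\leqslant g(y)e^{\lambda d(x,y)/4}$, we get
\[\int_Yg(x)w(x,y)\,dx\leqslant Cg(y)\sum_{l,m\geqslant0}e^{-\lambda l/4-m/2}\leqslant Cg(y).\]
Now multiply by $\Phi(y)$ and integrate.
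\end{proof}

\subsection{Plane waves}
Let $n=2k+1$ and $\xi\in\partial\HH^n$. Choose upper half-space coordinates $(z,u)\in\R^{2k}\times\R_{>0}$ with $\xi=\infty$. A \emph{plane wave with source $\xi$} is a non-zero $k$-form
\[\alpha=\sum_Ia_I\,dz_I,\qquad a=(a_I)\in\Lambda^k\R^{2k}\text{ constant}.\]
It is harmonic, and $|\alpha|^2=|a|^2e^{-2kb}$, where $b=-\log u$ is a Busemann function. We call $\nabla b$ its \emph{direction field}.

In the hyperboloid model, identify vectors of $\R^{n,1}$ with linear forms, and represent $\xi$ by a null vector. Then $z_m=\langle x,e_m\rangle/\langle x,\xi\rangle$ for orthonormal vectors $e_m\perp\xi$, and therefore
\[\alpha=\langle x,\xi\rangle^{-k-1}\,\iota_x\omega,\qquad \omega=\xi\wedge\sum_Ia_Ie_I\in\Lambda^{k+1}\R^{n,1},\]
where $x$ is the position vector field. The line $\R\omega$ depends continuously and equivariantly on $\alpha$. We call it the \emph{line of $\alpha$}. The form $\alpha$ extends smoothly to the closed Klein ball minus $\xi$.

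For $\omega,\omega'\in\Lambda^{k+1}\R^{n,1}$, let $B(\omega,\omega')$ be the pull-back of the $2k$-form $\iota_x\omega\wedge\iota_x\omega'$ to the light cone. The map $B$ is bilinear. If $\omega,\omega'$ span the lines of plane waves $\alpha,\alpha'$, then $B(\omega,\omega')=0$ if and only if $\alpha\wedge\alpha'$ restricts to zero on $\partial\HH^n$ away from the two sources. In this case we say that $\alpha$ and $\alpha'$ are \emph{orthogonal}.

\begin{lemma}\label{lem:borel}
There is no $\SO^+(n,1)$-invariant probability measure on the space of linear subspaces of $\Lambda^{k+1}\R^{n,1}$ for which almost every subspace is spanned by the lines of a non-empty family of plane waves, any two of which (equal or not) are orthogonal.
\end{lemma}

\begin{proof}
We use Furstenberg's form of the Borel density theorem \cite{Fur}: an invariant probability measure on the projective space of a finite-dimensional representation of $\SO^+(n,1)$ is supported on fixed points. Applied to exterior powers, it gives an invariant subspace $W$ that contains the line of a plane wave and on which $B$ vanishes.

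Let this plane wave have source $\xi$ and coefficient $a$. The set $\{a'\in\Lambda^k\R^{2k}:\xi\wedge a'\in W\}$ is an $\SO(2k)$-invariant subspace. The complexification of $\Lambda^k\R^{2k}$ is the sum of two inequivalent irreducible representations, and the Euclidean Hodge star is scalar on each. Hence $\xi\wedge *a\in W$. Since $a\wedge *a\neq0$, the map $B$ does not vanish on $W$, a contradiction.
\end{proof}

\subsection{Dehn filling}\label{sub:filling}
Let $G<\Isom(\HH^n)$ be a non-uniform lattice. Choose a $G$-invariant family of disjoint closed horoballs centered at the parabolic points. Let $\tau\colon\HH^n\to[0,\infty)$ be the distance to the complement of these horoballs. For a filling $\bg=G/K$ put
\[Y=K\backslash\HH^n,\qquad Y_0=\{\tau=0\}\subset Y.\]
We call $\tau$ the \emph{depth}, and we call the components of $\{\tau>0\}\subset Y$ the \emph{cusps} of $Y$. The group $\bg$ acts on $Y$ by isometries, and it acts cocompactly on each set $\{\tau\leqslant D\}$.

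\begin{proposition}\label{prop:facts}
There is $\delta=\delta(G)$ such that, given $D,R>0$, every sufficiently deep filling has the following properties.
\begin{enumerate}
\item[(i)] Each $N_l$ consists of translations, and $K\cap H_l=N_l$.
\item[(ii)] $Y$ is a $(\delta,0)$-manifold.
\item[(iii)] The injectivity radius of $Y$ is at least $R$ on $\{\tau\leqslant D\}$.
\item[(iv)] $b^{(2)}_j(\bg,\{\bh_l\})=b^{(2)}_j(Y_0,\partial Y_0;\bg)$ for all $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \cite[Theorem 1.1]{Osin}, for deep fillings we have $K\cap H_l=N_l$, and $K$ avoids any given finite subset of $G\smallsetminus\{1\}$. This gives (iii). Suppose that $h\in N_l$ has non-trivial linear part. Then its commutator with one of a fixed set of generators of the translation subgroup of $H_l$ is a non-trivial translation from a fixed finite list. Deep fillings avoid this list, which proves (i).

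For deep fillings $K$ is a free product of conjugates of the $N_l$ \cite{Sun,GMS}, so $Y$ is an oriented hyperbolic manifold. The cusped spaces of sufficiently deep fillings are uniformly hyperbolic; see \cite[Proposition 2.3]{AGM} and \cite[\S2]{GMS}. Up to loops and multiple edges, they are the quotients by $K$ of the cusped space of $G$. That space is $G$-equivariantly quasi-isometric to $\HH^n$ (see \cite{HH}), and an equivariant quasi-isometry descends to the quotients with uniform constants. This proves (ii).

Finally, the excision theorem of Petrosyan and Sun \cite[\S4.1 and \S5.1]{PS} says that, for deep fillings, the pairs $(\bg,\{\bh_l\})$ and $(G,\{H_l\})$ have the same homology with coefficients in the von Neumann algebra of $\bg$. The complement of the open horoballs in $\HH^n$ is contractible, so are its boundary components, and $G$ acts with finite stabilizers. This gives (iv).
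\end{proof}

\section{Blowing up harmonic forms}\label{sec:blowup}

In this section $n=2k+1$. Let $Y_i$ be a sequence of $(\delta,\eps_i)$-manifolds with $\eps_i\to0$. Let $x_i\in Y_i$ be points at which the injectivity radius tends to infinity, each equipped with an oriented orthonormal frame. Normal coordinates identify larger and larger balls around $x_i$ with balls around a base point $0\in\HH^n$. By Rauch's theorem these identifications are $(1+o(1))$-bi-Lipschitz on each fixed ball. Limits are taken in these coordinates.

At a point $y$ where the injectivity radius is at least $1$, a harmonic form satisfies
\[|\alpha(y)|+|\nabla\alpha(y)|\leqslant C\|\alpha\|_{L^2(B(y,1))},\]
by elliptic regularity in harmonic coordinates. Radially parallel frames have uniformly bounded connection forms on each fixed ball. So a sequence of harmonic forms that is bounded in $L^2$ on each fixed ball has a locally uniformly convergent subsequence. The limit is weakly closed and coclosed, and hence harmonic.

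\begin{definition}
Let $\alpha_i$ be $L^2$ harmonic $k$-forms on $Y_i$. Let $o_i\in Y_i$ be centers, with associated fields $v_i$ and weights $w_i$. The sequence $(\alpha_i,o_i)$ is \emph{tame at $x_i$} if
\[\sup_i\int_{Y_i}w_i(x_i,\cdot)\,|\alpha_i|^2<\infty\qquad\text{and}\qquad\int_{Y_i}w_i(x_i,\cdot)\,|\iota_{v_i}\alpha_i|^2\longrightarrow0.\]
\end{definition}

No uniform bound on $\|\alpha_i\|_{L^2}$ is assumed.

\begin{proposition}\label{prop:wave}
A tame sequence has a subsequence along which $\alpha_i$ converges locally uniformly to a form $\alpha$. If $\alpha\neq0$, then $\alpha$ is a plane wave. In that case the geodesics $[x_i,o_i]$ converge to the ray from $0$ to the source of $\alpha$, and $v_i$ converges in $L^2_{\mathrm{loc}}$ to its direction field.
\end{proposition}

\begin{proof}
Since $w_i(x_i,y)\geqslant e^{-(n+1/2)d(x_i,y)}$, a subsequence converges to a harmonic form $\alpha$ with
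\begin{equation}\label{eq:growth}
\int_{\HH^n}e^{-(n+1/2)d(0,\cdot)}|\alpha|^2<\infty.
\end{equation}
A plane wave determines its source, so we may pass to further subsequences. We may thus assume that $d(o_i,\cdot)-d(o_i,x_i)$ converges locally uniformly to a $1$-Lipschitz function $b$.

If $d(o_i,x_i)$ stays bounded, then up to a constant $b$ is the distance from a point $o\in\HH^n$. If $d(o_i,x_i)\to\infty$, then from every point there starts a ray along which $b$ decreases at unit speed, namely a limit of minimizing geodesics to $o_i$. By $\delta$-hyperbolicity all these rays end at the same point $\xi$. Asymptotic rays in $\HH^n$ approach each other, so $b$ is a Busemann function of $\xi$.

In both cases $|\nabla b|=1$. The fields $v_i$ converge weakly to $\nabla b$ and their norms converge, so they converge in $L^2_{\mathrm{loc}}$. By tameness, $\iota_{\nabla b}\alpha=0$. As $\alpha$ is closed, it is invariant under the flow of $\nabla b$.

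In the first case $\alpha$ is pulled back from a sphere by the radial projection from $o$. Since $\alpha$ is bounded near $o$ and $k\geqslant1$, it is zero.

In the second case, $\alpha=\sum_Ia_I(z)\,dz_I$ in upper half-space coordinates with $\xi=\infty$. The equations $d\alpha=0=d{*\alpha}$ say that $a$ is closed and coclosed on Euclidean $\R^{2k}$. So the $a_I$ are harmonic functions. The region $\{|z|\leqslant R,\ R\leqslant u\leqslant2R\}$ has constant volume and lies at distance $\log R+O(1)$ from $0$, and $|\alpha|^2=u^{2k}|a|^2$. By \eqref{eq:growth}, the mean of $|a|^2$ over $\{|z|\leqslant R\}$ is $O(R^{3/2})$. By Liouville's theorem $a$ is constant.
\end{proof}

The next proposition is the main point of the paper.

\begin{proposition}\label{prop:orth}
Let $(\alpha_i,o_i)$ and $(\alpha'_i,o'_i)$ be tame at $x_i$, and suppose that $\alpha_i$ and $\alpha'_i$ converge to plane waves $\alpha$ and $\alpha'$. Then $\alpha$ and $\alpha'$ are orthogonal.
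\end{proposition}

\begin{proof}
Let $f$ be a smooth function on the closed Klein ball that vanishes near both sources. By Stokes' theorem it suffices to show that
\begin{equation}\label{eq:goal}
\int_{\HH^n}df\wedge\alpha\wedge\alpha'=0.
\end{equation}
Fix $R$, and regard $f$ as a function on $B_i=B(x_i,R)$ for large $i$. All Gromov products are based at $x_i$. The constants $L_1,L_2,S$ and the implied constants below may depend on $f$ and on the two sequences, but not on $R$ or on $i$, provided that $i$ is large in terms of $R$.

In $\HH^n$ we have $|df|=O(e^{-d(0,\cdot)})$. Integrating along geodesics gives
\begin{equation}\label{eq:lip}
|f(y)-f(z)|\leqslant L_1e^{-(y|z)}\min\{1,d(y,z)\}\qquad\text{for }y,z\in B_i.
\end{equation}
Suppose that $y\in B_i$ and $f(y)\neq0$. By Proposition \ref{prop:wave}, either $d(x_i,y)$ is bounded, or the angles that $[x_i,y]$ makes with $[x_i,o_i]$ and with $[x_i,o_i']$ are bounded below. In both cases $(o_i|y)\leqslant S$ and $(o'_i|y)\leqslant S$ for a constant $S$. Put
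\[V_i=\big\{z\in Y_i:\max\{(o_i|z),(o'_i|z)\}\geqslant S+\delta+1\big\}.\]
Then $f=0$ on $B_i\cap V_i$. Moreover, if $f(y)\neq0$ and $z\in V_i$, then $d(y,z)\geqslant1$, and $(y|z)\leqslant S+\delta$ by hyperbolicity.

By \eqref{eq:floyd} and \eqref{eq:lip}, the function equal to $f$ on $B_i$ and to $0$ on $V_i$ is therefore $L_2$-Lipschitz for the metric $d_{x_i}$. Extend it to a bounded function $f_i$ on $Y_i$ with the same Lipschitz constant. Then $|df_i|\leqslant L_2e^{-\lambda d(x_i,\cdot)}$ almost everywhere, and $df_i=0$ almost everywhere on $V_i$.

Outside $V_i$, both weights $w_i(x_i,\cdot)$ and $w'_i(x_i,\cdot)$ are at least a constant multiple of $e^{-\lambda d(x_i,\cdot)/2}$. So \eqref{eq:flux}, the Cauchy--Schwarz inequality and tameness give
\[\Big|\int_{B_i}df\wedge\alpha_i\wedge\alpha'_i\Big|=\Big|\int_{Y_i\smallsetminus(B_i\cup V_i)}df_i\wedge\alpha_i\wedge\alpha'_i\Big|=O(e^{-\lambda R/2}).\]
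Letting first $i\to\infty$ and then $R\to\infty$ proves \eqref{eq:goal}.
\end{proof}

\section{Pinched manifolds}\label{sec:pinched}

\begin{theorem}\label{thm:pinched}
For every $n\geqslant3$ there is $\eps(n)>0$ with the following property. If a closed $n$-manifold $M$ has sectional curvature in $[-(1+\eps(n))^2,-1]$, then its universal cover has no non-zero $L^2$ harmonic form of degree $j\neq n/2$.
\end{theorem}

\begin{proof}
We may assume that $M=\Gamma\backslash Y$ is oriented and has curvature in $[-(1+\eps)^2,-1]$, with $\eps>0$ small. The universal cover $Y$ is CAT$(-1)$, so it is a $(\delta,\eps)$-manifold for a universal $\delta$. Let $\alpha\neq0$ be an $L^2$ harmonic $j$-form on $Y$, with $j\leqslant(n-1)/2$. Fix any center $o$, and write $r=d(o,\cdot)$.

On $v^\perp$ the eigenvalues of $\nabla v$ lie between $\coth r$ and $(1+\eps)\coth((1+\eps)r)\leqslant\coth r+\eps$. By \eqref{eq:DX} and \eqref{eq:trace}, every bounded Lipschitz function $g\geqslant0$ satisfies
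\begin{equation}\label{eq:DXp}
\int_Yg\,\big(\kappa|\alpha|^2+|\iota_v\alpha|^2\big)+\int_YT(v,\nabla g)\leqslant C\eps\int_Yg|\alpha|^2.
\end{equation}
If $\kappa\geqslant1/2$ and $\eps$ is small, then $g=1$ gives a contradiction. This is the argument of \cite{DX}.

It remains to treat $n=2k+1$ and $j=k$. Suppose that there is a sequence of examples with $\eps\to0$. We suppress the index, and all limits below are taken along this sequence.

\medskip\noindent\emph{The choice of weight.} Define $\Gamma$-invariant functions
\[\rho(x)=\sum_{\gamma\in\Gamma}|\alpha(\gamma x)|^2,\qquad\trho(x)=\int_Ye^{-n\,d(x,y)}\rho(y)\,dy.\]
The function $\rho$ is bounded, by the elliptic estimate and cocompactness. So $\trho$ is finite and positive, and $\log\trho$ is $n$-Lipschitz. Put $\theta=\sqrt\eps$, and let $g$ be the constant multiple of $\trho^{\,-\theta}$ for which $\int_Yg|\alpha|^2=1$. As $M$ is compact, $g$ is bounded and Lipschitz. Also $\log g$ is $n\theta$-Lipschitz.

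Inequality \eqref{eq:DXp} now reads
\[\int_Yg|\iota_v\alpha|^2-\theta\int_Yg\,T(v,\nabla\log\trho)\leqslant C\theta^2.\]
It shows first that
\begin{equation}\label{eq:normal}
\int_Yg|\iota_v\alpha|^2\leqslant C\theta.
\end{equation}
It also shows that $\int_Yg\,T(v,\nabla\log\trho)\geqslant-C\theta$. By \eqref{eq:normal} and the definition of $T$, this gives
\begin{equation}\label{eq:drift}
\int_Yg|\alpha|^2\langle v,\nabla\log\trho\rangle\geqslant-C\sqrt\theta.
\end{equation}

\medskip\noindent\emph{Random blow-ups.} The Liouville measure on the oriented orthonormal frame bundle of $M$ is invariant under $\SO(n)$. It is also invariant under the frame flow $\varphi_t$, which transports a frame $F$ along the geodesic in the direction of its first vector $e_1(F)$. Let $\nu$ be the probability measure with density $g\rho$ with respect to it. We regard functions on $M$ as functions of frames.

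Choose a frame $F$ according to $\nu$, and lift it to a frame at a point $x\in Y$. Then choose $\gamma\in\Gamma$ with probability $|\alpha(\gamma x)|^2/\rho(x)$. The point $\gamma x$ has density $g|\alpha|^2$ on $Y$. By Lemma \ref{lem:schur}, \eqref{eq:normal} and Markov's inequality, for every $A>0$ the inequalities
\[\int_Yw(\gamma x,\cdot)|\alpha|^2\leqslant A|\alpha(\gamma x)|^2,\qquad\int_Yw(\gamma x,\cdot)|\iota_v\alpha|^2\leqslant\sqrt\theta\,|\alpha(\gamma x)|^2\]
hold with probability at least $1-C/A-C\sqrt\theta$. Along any sequence of choices that satisfy them, $(\gamma^*\alpha/|\alpha(\gamma x)|,\gamma^{-1}o)$ is tame at $x$ and has norm one at $x$. Since $\nabla v$ is bounded away from $o$, the convergence of the fields in Proposition \ref{prop:wave} is here locally uniform. As $A$ is arbitrary, we obtain the following.

\begin{enumerate}
\item[($*$)] On each fixed ball in normal coordinates at $\gamma F$, the uniform distance from $(\alpha/|\alpha(\gamma x)|,\,v)$ to the set of pairs formed by a plane wave and its direction field tends to zero in probability.
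\end{enumerate}

Let $\overline\cP$ be the compact space of pairs $(a,e)$, where $a\in\Lambda^k\R^n$ and $e\in\R^n$ have norm one. Evaluating a plane wave and its direction field at $0$ identifies the plane waves of norm one at $0$ with $\cP=\{(a,e):\iota_ea=0\}$. Isometries of $\HH^n$ act on $\cP$ by pull-back followed by rescaling.

Let $\pi_\gamma(F)\in\overline\cP$ be the pair $(\alpha/|\alpha|,v)$ at $\gamma x$, written in the frame $\gamma F$. Define a probability measure on $\overline\cP$ by
\[\sigma_F=\sum_{\gamma\in\Gamma}\frac{|\alpha(\gamma x)|^2}{\rho(x)}\,\delta_{\pi_\gamma(F)}.\]
It does not depend on the lift of $F$. For $t\geqslant0$, the squared norm of the plane wave $(a,e)$ at the point $\exp_0(te_1)$ is
\[P_t(a,e)=\big(\cosh t+\langle e,e_1\rangle\sinh t\big)^{-(n-1)}.\]
This is the Poisson kernel, so its mean over $e\in S^{n-1}$ is $1$. Put
\[q_t(F)=\frac{\rho(\varphi_tF)}{\rho(F)},\qquad h_t(F)=\int P_t\,d\sigma_F.\]

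\begin{claim}\label{cl:1}
For each $t\geqslant0$ we have $\E q_t\leqslant e^{n\theta t}$, $\E h_t=1$ and $\E|q_t-h_t|\to0$.
\end{claim}

\begin{proof}[Proof of the claim]
The first assertion follows from $g\leqslant e^{n\theta t}g\circ\varphi_t$ and the invariance of the Liouville measure. The second follows from the $\SO(n)$-invariance of $\nu$.

Given $F$, the conditional expectation of $|\alpha|^2(\gamma\varphi_tF)/|\alpha|^2(\gamma F)$ is at most $q_t(F)$. By ($*$), this ratio differs from $P_t(\pi_\gamma(F))$ by a quantity that tends to zero in probability. Since $P_t$ is bounded and the ratio is non-negative, $\E\max\{h_t-q_t,0\}\to0$. Together with the first two assertions, this gives the third.
\end{proof}

\begin{claim}\label{cl:2}
In probability, $\trho/\rho$ tends to a positive constant and $\nabla\log\trho$ tends to zero.
\end{claim}

\begin{proof}[Proof of the claim]
Let $dF$ be the Haar probability measure on the frames at $x$. In polar coordinates,
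\begin{align*}
\frac{\trho(x)}{\rho(x)}&=\int_0^\infty\!\!\int e^{-nt}J(t,F)\,q_t(F)\,dF\,dt,\\
\frac{\nabla\trho(x)}{\rho(x)}&=n\int_0^\infty\!\!\int e^{-nt}J(t,F)\,q_t(F)\,e_1(F)\,dF\,dt.
\end{align*}
Here the Jacobian $J$ is at most $Ce^{(n-1/2)t}$, and for each $t$ it converges uniformly in $F$ to a constant multiple of $\sinh^{n-1}t$. By Claim \ref{cl:1} and dominated convergence in $t$, we may replace $J$ by its limit and $q_t$ by $h_t$, with an error that tends to zero in $L^1(\nu)$.

Let $\bar v(x)\in T_xY$ be the conditional mean of the vector $\gamma^{-1}_*v(\gamma x)$. We have $\int h_t\,dF=1$. Since $P_t$ is a decreasing function of $\langle e,e_1\rangle$, the vector $\int h_t\,e_1\,dF$ is a negative multiple of $\bar v(x)$ for $t>0$, with a coefficient depending only on $n$ and $t$. So there are constants $c_0,c_1>0$ such that, in probability,
\[\trho/\rho\longrightarrow c_0,\qquad\nabla\log\trho+c_1\bar v\longrightarrow0.\]
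The left-hand side of \eqref{eq:drift} equals $\E\langle\bar v,\nabla\log\trho\rangle$. Both vectors are bounded, so this is $-c_1\E|\bar v|^2+o(1)$. Hence \eqref{eq:drift} forces $\bar v\to0$, and the claim follows.
\end{proof}

\begin{claim}\label{cl:3}
For each $t\geqslant0$, both $q_t$ and $h_t$ tend to $1$ in probability, and $(\varphi_t)_*\nu-\nu$ tends to zero in total variation.
\end{claim}

\begin{proof}[Proof of the claim]
For any Borel set $Z$ of frames,
\[\nu(Z)\geqslant e^{-n\theta t}\int_{\varphi_t^{-1}Z}q_t\,d\nu.\]
Since $h_t\geqslant e^{-(n-1)t}$, Claim \ref{cl:1} shows that $\nu(Z)\to0$ implies $\nu(\varphi_t^{-1}Z)\to0$. So Claim \ref{cl:2} also holds at $\varphi_sF$, for every $s\in[0,t]$. Integrating the bounded field $\nabla\log\trho$ along the orbit gives $\trho(\varphi_tF)/\trho(F)\to1$. Therefore $q_t\to1$, and hence $h_t\to1$.

It follows that $(g\rho)(\varphi_tF)/(g\rho)(F)\to1$ in probability. The numerator and the denominator are both probability densities, so the last assertion follows.
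\end{proof}

\noindent\emph{The limit.} Pass to a subsequence along which $\sigma_F$ converges in law to a random probability measure $\sigma$ on $\overline\cP$. By ($*$), $\sigma$ is almost surely supported on $\cP$. Let $W(\sigma)\subset\Lambda^{k+1}\R^{n,1}$ be the span of the lines of the plane waves in its support.

Choose $\gamma$ and $\gamma'$ as above, independently given $F$, and apply Proposition \ref{prop:orth} to the normalized forms $\gamma^*\alpha$ and $\gamma'^*\alpha$ at $x$. It shows that the distance from $(\pi_\gamma(F),\pi_{\gamma'}(F))$ to the closed set of orthogonal pairs in $\cP\times\cP$ tends to zero in probability. So $\sigma\otimes\sigma$ is almost surely supported on this set. In other words, any two plane waves in the support of $\sigma$ are orthogonal.

The law of $\sigma$ is $\SO(n)$-invariant, because $\nu$ is. Let $A_t\in\SO^+(n,1)$ be the translation by $t$ along the geodesic through $0$ in the direction $e_1$. By ($*$), with probability tending to one, $\pi_\gamma(F)$ is close to some $\pi\in\cP$ and $\pi_\gamma(\varphi_tF)$ is close to $A_t^*\pi$. By ($*$) and Claim \ref{cl:3}, the weight of $\gamma$ in $\sigma_{\varphi_tF}$ is then $P_t(\pi)+o(1)$ times its weight in $\sigma_F$. These weights add up to $1-o(1)$, since $h_t\to1$. Thus $\sigma_{\varphi_tF}$ converges in law to the image of the measure $P_t\,\sigma$ under $A_t^*$.

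By Claim \ref{cl:3}, $\sigma_{\varphi_tF}$ also converges in law to $\sigma$. Since $P_t>0$, the measures $P_t\,\sigma$ and $\sigma$ have the same support. So the law of $W(\sigma)$ is invariant under $A_t$. The group $\SO^+(n,1)$ is generated by $\SO(n)$ and the $A_t$, and we have contradicted Lemma \ref{lem:borel}.
\end{proof}

\section{Dehn fillings}\label{sec:filling}

We fix a non-uniform lattice $G$ and use the notation of Section \ref{sub:filling}. The aim of the first two subsections is the following theorem.

\begin{theorem}\label{thm:Y}
For every sufficiently deep filling, $Y=K\backslash\HH^n$ has no non-zero $L^2$ harmonic form of degree $j\neq n/2$.
\end{theorem}

\subsection{The radial component}
Let $\alpha$ be an $L^2$ harmonic $j$-form on $Y$, with $j\leqslant(n-1)/2$. Fix a center $o\in Y_0$. In the cusps write $\partial_\tau=\nabla\tau$, and put
\[m=\int_{\{\tau\leqslant1\}}|\alpha|^2.\]

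\begin{lemma}\label{lem:cusp}
We have
\[\int_{\{\tau\geqslant1\}}|\iota_{\partial_\tau}\alpha|^2\leqslant \frac m2,\qquad\text{and}\qquad\int_{\{s\leqslant\tau\leqslant s+1\}}|\alpha|^2\leqslant2m\quad\text{for all }s\geqslant1.\]
In particular, $m=0$ implies $\alpha=0$.
\end{lemma}

\begin{proof}
The field $X=-\partial_\tau$ satisfies $\nabla X=\Pi_X$. Let $g=g(\tau)\geqslant0$ be a bounded Lipschitz function with $g(0)=0$. Then \eqref{eq:DX} and \eqref{eq:trace} give
\[\int g\,\big(\kappa|\alpha|^2+|\iota_{\partial_\tau}\alpha|^2\big)=\int g'\,\big(\tfrac12|\alpha|^2-|\iota_{\partial_\tau}\alpha|^2\big).\]
The choice $g=\min\{\tau,1\}$ gives the first bound. The choice $g=\max\{0,\min\{\tau,1,s+1-\tau\}\}$ gives
\[\int_{\{s\leqslant\tau\leqslant s+1\}}\big(\tfrac12|\alpha|^2-|\iota_{\partial_\tau}\alpha|^2\big)\leqslant \frac m2,\]
and the second bound follows from the first.
\end{proof}

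We will cut off the field $v$ inside the cusps. The main error this creates has a favorable sign, except on the set
\[U=\{y:\tau(y)>0,\ \langle v,\partial_\tau\rangle>0\},\]
where geodesics from $o$ are still climbing. The next lemma shows that $U$ carries little mass.

\begin{lemma}\label{lem:tube}
For every $\theta>0$ there is $C_\theta$ such that, for every large integer $D$ and every sufficiently deep filling (in terms of $\theta$ and $D$),
\[\int_{U\cap\{D\leqslant\tau\leqslant2D\}}|\alpha|^2\leqslant(C\theta D+C_\theta)\,m.\]
\end{lemma}

\begin{proof}
By Proposition \ref{prop:facts}, we may assume that the injectivity radius is as large as we like on $\{\tau\leqslant3D\}$.

Let $x,y\in U$ lie in the same cusp, with depths in $[s,s+1]\subset[D,2D]$. The vertical rays from $x$ and $y$ are minimizing, since $\tau$ is $1$-Lipschitz, and they approach each other. Choose a point $z$ far up the first ray, within distance $1$ of the second. At each of $x$ and $y$, the vertical ray makes an angle of at least $\pi/2$ with the geodesic to $o$. So $(o|z)_x\leqslant C$ and $(o|z)_y\leqslant C$. Thus $x$ and $y$ are within $C$ of $[o,z]$, and their distances to $z$ differ by at most $C$. Hence $d(x,y)\leqslant\ell$ for some $\ell=\ell(\delta)$.

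Next let $B$ be a ball of radius $\ell$ centered at depth $s\in[D,2D]$, where $D\geqslant\ell+2$. Let $Z$ be the slab $\{|\tau-s|<\ell+1\}$ in the same cusp. We claim that
\begin{equation}\label{eq:ball}
\int_B|\alpha|^2\leqslant\theta\int_Z|\alpha|^2+C'_\theta\int_Z|\iota_{\partial_\tau}\alpha|^2,
\end{equation}
provided that $C'_\theta$ and the injectivity radius at the center of $B$ are large in terms of $\theta$. Otherwise, normalize a sequence of counterexamples by $\int_Z|\alpha|^2=1$ and pass to a limit. The limit is a non-zero $L^2$ harmonic form on a horospherical slab of $\HH^n$, with no vertical component. As in Proposition \ref{prop:wave}, its coefficients are independent of the height and harmonic on $\R^{n-1}$. They are also square integrable, so they vanish. This contradiction proves \eqref{eq:ball}.

By the second paragraph, $U\cap\{D\leqslant\tau\leqslant2D\}$ is covered by such balls, with at most one ball for each cusp and each unit interval of depth. The corresponding slabs overlap at most $C$ times. Now sum \eqref{eq:ball} and apply Lemma \ref{lem:cusp}.
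\end{proof}

\begin{proposition}\label{prop:radial}
Given $\eta>0$, for every sufficiently deep filling and every $\alpha$ as above,
\[\int_Ye^{-\lambda\tau/4}\big(\kappa|\alpha|^2+|\iota_v\alpha|^2\big)\leqslant\eta\,m.\]
\end{proposition}

\begin{proof}
Let $\theta$, $D$ and $\eps$ be parameters, to be chosen in this order. Suppose that the injectivity radius is at least $R$ on $\{\tau\leqslant3D\}$, where $R$ is large in terms of $\eps$.

We first smooth the field $v$. Choose a maximal $1$-separated set $\{y_q\}$ in $\{\tau\leqslant2D\}$. Choose a partition of unity $\{\phi_q\}$ on $\{\tau\leqslant 2D\}$, subordinate to the balls $B(y_q,2)$, with $\sum_q|\nabla\phi_q|\leqslant C$. Lift a minimizing geodesic $[y_q,o]$ to $\HH^n$. Let $X_q$ be the unit field on $B(y_q,2)$ that points away from the lifted endpoint $o$.

If $d(y_q,o)\leqslant R/4$, then $X_q=v$. Otherwise, for $y\in B(y_q,2)$, minimizing geodesics from $y$ and from $y_q$ to $o$ are $C$-close at time $R/8$. Up to that time they lie in an embedded hyperbolic ball. So in both cases $|X_q-v|\leqslant\eps$ almost everywhere on $B(y_q,2)$.

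Put $X=\sum_q\phi_qX_q$. Each $\nabla X_q$ is a multiple of $\Pi_{X_q}$ by a factor at least $1$, and $\sum_q\nabla\phi_q=0$. So \eqref{eq:trace} gives
\begin{align*}
\langle T,\nabla X\rangle&=\sum_q\phi_q\langle T,\nabla X_q\rangle+\sum_qT(X_q-v,\nabla\phi_q)\\
&\geqslant\kappa|\alpha|^2+|\iota_v\alpha|^2-C\eps|\alpha|^2.
\end{align*}

Apply \eqref{eq:DX} with the function $g$ that equals $1$ for $\tau\leqslant D$, vanishes for $\tau\geqslant2D$, and is linear in $\tau$ in between. By Lemma \ref{lem:cusp},
\[\int_{\{\tau\leqslant D\}}\big(\kappa|\alpha|^2+|\iota_v\alpha|^2\big)\leqslant C\eps Dm+\frac1D\int_{\{D\leqslant\tau\leqslant2D\}}T(v,\partial_\tau).\]
We have $T(v,\partial_\tau)\leqslant\frac12|\alpha|^2\mathbf 1_U+|\alpha||\iota_{\partial_\tau}\alpha|$. By Lemmas \ref{lem:cusp} and \ref{lem:tube} and the Cauchy--Schwarz inequality, the right-hand side above is at most
\[C\big(\eps D+\theta+C_\theta/D+D^{-1/2}\big)\,m.\]
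By Lemma \ref{lem:cusp}, the region $\{\tau\geqslant D\}$ contributes at most $Ce^{-\lambda D/4}m$ to the integral in the statement. Now take $\theta$ small, then $D$ large, and then $\eps$ small.
\end{proof}

\subsection{Vanishing of harmonic forms}

\begin{proof}[Proof of Theorem \ref{thm:Y}]
If $\kappa\geqslant1/2$, then Proposition \ref{prop:radial} with small $\eta$ gives $m=0$, and so $\alpha=0$.

Let $n=2k+1$ and $j=k$. If the theorem fails, there is a sequence of fillings that eventually avoid every finite subset of $G\smallsetminus\{1\}$, together with non-zero $L^2$ harmonic $k$-forms $\alpha_i$ on the manifolds $Y_i$. Put $g=e^{-\lambda\tau/4}$. By Lemma \ref{lem:cusp} and Proposition \ref{prop:radial}, there are positive numbers $\eta_i\to0$ such that
\[\Phi_i=|\alpha_i|^2+\eta_i^{-1}|\iota_{v_i}\alpha_i|^2\qquad\text{satisfies}\qquad\int_{Y_i}g\,\Phi_i\leqslant C\int_{\{\tau\leqslant1\}}|\alpha_i|^2.\]
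By Lemma \ref{lem:schur}, there is a point $x_i$ with $\tau(x_i)\leqslant1$ and
\[0<\int_{Y_i}w_i(x_i,\cdot)\,\Phi_i\leqslant C|\alpha_i(x_i)|^2.\]
Rescale so that $|\alpha_i(x_i)|=1$. Then $(\alpha_i,o_i)$ is tame at $x_i$.

After translating $(\alpha_i,o_i,x_i)$ by an element of $G$, we may assume that $x_i$ stays at bounded distance from the image $\bar0\in Y_i$ of $0\in\HH^n$. The sequence is then tame at $\bar0$, and at $\gamma\bar0$ for every fixed $\gamma\in G$. By Proposition \ref{prop:wave}, the lifts of the $\alpha_i$ to $\HH^n$ converge along a subsequence to a plane wave $\alpha$. For each $\gamma\in G$, the sequence $(\gamma^*\alpha_i,\gamma^{-1}o_i)$ is tame at $\bar0$ and converges to $\gamma^*\alpha$. By Proposition \ref{prop:orth}, any two of the plane waves $\gamma^*\alpha$ are orthogonal.

The span $W$ of their lines is $G$-invariant. Since $G$ is a lattice, the $\SO^+(n,1)$-orbit of $W$ carries an invariant probability measure. This contradicts Lemma \ref{lem:borel}.
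\end{proof}

\subsection{$L^2$-Betti numbers}

\begin{theorem}\label{thm:formula}
Put $s=\sum_l1/|\bh_l|$, and let $c_{n,j}$ be as in Theorem \ref{intro:filling}. Every sufficiently deep filling satisfies $b^{(2)}_j(\bg)=b^{(2)}_j(G)+c_{n,j}\,s$ for all $j$.
\end{theorem}

\begin{proof}
Let $a_j$, $r_j$ and $\beta_j$ be the $j$-th $L^2$-Betti numbers of $Y_0$, of $(Y_0,\partial Y_0)$ and of $\partial Y_0$, with respect to $\bg$. The action is proper and cocompact. So these numbers are the von Neumann dimensions of the reduced $L^2$ de Rham cohomology spaces $\overline H{}^j$, the sequence of the pair is weakly exact, and $r_j=a_{n-j}$ by duality; see \cite{Dod77,CG} and \cite[Chapters 1 and 6]{Luck}.

The components of $\partial Y_0$ are the translates of the flat manifolds $N_l\backslash\R^{n-1}$. Such a manifold is a torus if $\bh_l$ is finite, and otherwise it has no non-zero $L^2$ harmonic forms. Hence $\beta_j=\binom{n-1}{j}s$.

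Let $j\neq n/2$. By Theorem \ref{thm:Y} and the Hodge decomposition, every closed $L^2$ form of degree $j$ on $Y$ is a limit of differentials of compactly supported forms. So its restriction to $Y_0$ is zero in $\overline H{}^j(Y_0)$. We apply this in two ways.

First, relative classes extend by zero to $Y$. So the map $\overline H{}^j(Y_0,\partial Y_0)\to\overline H{}^j(Y_0)$ vanishes for $j\neq n/2$.

Second, let $j<(n-1)/2$, and pull back a harmonic representative of a class in $\overline H{}^j(Y_0)$ along the vertical retraction $Y\to Y_0$. The result is weakly closed. It is square integrable, because the restriction of the representative to $\partial Y_0$ is square integrable and $\int_0^\infty e^{(2j-n+1)\tau}d\tau<\infty$. Hence $a_j=0$ for $j<(n-1)/2$.

The sequence of the pair and duality now give
\[r_j=\beta_{j-1}\ \text{ for }j<n/2,\qquad r_j=0\ \text{ for }j>(n+1)/2.\]
If $n=2k+1$, they also give $\beta_k=a_k+r_{k+1}=2r_{k+1}$. If $n=2k$, then $\sum_j(-1)^jr_j=\chi(G)$, since $\chi(H_l)=0$. In that case
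\[r_k=(-1)^k\chi(G)+\beta_{k-2}-\beta_{k-3}+\dots=(-1)^k\chi(G)+\tbinom{n-2}{k-2}s.\]

By Proposition \ref{prop:facts}(iv), $r_j=b^{(2)}_j(\bg,\{\bh_l\})$. The groups $\bh_l$ are amenable, so their only possibly non-zero $L^2$-Betti number is $b^{(2)}_0(\bh_l)=1/|\bh_l|$. Also $b^{(2)}_0(\bg)=a_0=0$. The exact sequence of the pair $(\bg,\{\bh_l\})$ therefore gives
\[b^{(2)}_1(\bg)=r_1-s=0,\qquad b^{(2)}_j(\bg)=r_j\ \text{ for }j\geqslant2.\]
The trivial filling is as deep as we like and has $s=0$. It recovers the known values of $b^{(2)}_j(G)$, which are $(-1)^{n/2}\chi(G)$ for $j=n/2$ and $0$ otherwise. The formula follows.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Einstein manifolds}

\begin{proof}[Proof of Corollary \ref{intro:einstein}]
Put $G=\pi_1(M)$ and $n=\dim M$. Let $\overline M$ be obtained by filling the cusps along primitive slopes $\gamma_l\in H_l\cong\Z^{n-1}$. Then $\pi_1(\overline M)=\bg$, with $N_l=\langle\gamma_l\rangle$. If the slopes are long, then the filling is deep and $\overline M$ is aspherical \cite{And06,FM}. The groups $\bh_l\cong\Z^{n-2}$ are infinite. So Theorem \ref{thm:formula} gives $b^{(2)}_j(\overline M)=b^{(2)}_j(G)=0$ for $j\neq n/2$.
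\end{proof}

\subsection{The middle degree and deficiency}

\begin{proof}[Proof of Corollary \ref{intro:LMP}]
For even $n$ we have $b^{(2)}_{n/2}(G)=|\chi(G)|$, which is positive by the Gauss--Bonnet theorem. So (i) follows from Theorem \ref{thm:formula}.

The group $\bg$ is finitely presented, since $G$ is finitely presented and the $N_l$ are finitely generated. By \cite[\S7.3]{Luck},
\[\defi(\bg)\leqslant1+b^{(2)}_1(\bg)-b^{(2)}_2(\bg)=1-b^{(2)}_2(G)-c_{n,2}\sum_{l}\frac1{|\bh_l|}.\]
As $c_{n,2}>0$ for all $n\geqslant3$, this proves (ii).
\end{proof}

\end{document}
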